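\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tn}{\tilde n}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}

\title[Hamiltonian cycles on the hexagonal lattice]
{Hamiltonian cycles and fully packed loops\\ on the hexagonal lattice from antisymmetric fusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the free energy of the fully packed loop model on the hexagonal lattice for every loop weight $0\le n<2$, proving the formula predicted by Batchelor, Suzuki and Yung. We also prove that the number of Hamiltonian cycles of long and wide hexagonal tubes grows by the factor $3^{3/4}/2$ per vertex. The loop transfer matrix is placed in the family of transfer matrices attached to the fundamental representations of $U_t(\widehat{sl}_3)$. Their alternating sum converts real solutions of the nested Bethe equations into eigenvalues, and a degree argument shows that the Perron--Frobenius eigenvalue is among them.
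\end{abstract}

\subjclass[2020]{82B20, 82B23, 05C45, 05A16, 81R50}
\keywords{Hamiltonian cycles, fully packed loops, fusion, nested Bethe ansatz}
\maketitle

\section{Introduction}

A Hamiltonian cycle of a graph is a cycle through all of its vertices. On a lattice, such cycles are the standard model of a compact polymer, and the basic problem is to find the exponential rate at which their number grows. Kasteleyn \cite{Kas} solved it for the oriented Manhattan lattice, where it reduces to counting spanning trees. For the hexagonal lattice it is the limit $n\to0$ of the \emph{fully packed loop model}, in which the vertices are covered by disjoint loops of weight $n$ each. That model goes back to Baxter \cite{Bax} and was studied further in \cite{Res,BN}.

Using the nested Bethe ansatz, Batchelor, Suzuki and Yung \cite{BSY} predicted that its free energy per vertex is
\begin{equation}\label{f}
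f(n)=\int_0^\infty\frac{\sinh^2(\gamma k)\,\sinh((\pi-\gamma)k)}{k\,\sinh(\pi k)\,\sinh(3\gamma k)}\,dk
\qquad (n=2\cos\gamma,\ 0<\gamma\le\tfrac\pi2).
\end{equation}
At $n=0$ this gives the growth rate proposed earlier by Suzuki \cite{Suz},
\begin{equation}\label{f0}
e^{f(0)}=\frac{3^{3/4}}{2}=1.13975\ldots.
\end{equation}
As far as we know, the only rigorous case in this range has been $n=1$, where one simply counts dimer coverings.

Our main results are Theorems \ref{th:free} and \ref{th:ham}. The first proves \eqref{f} for all $0\le n<2$, with free boundary conditions. The second proves that \eqref{f0} is the growth rate of Hamiltonian cycles on capped hexagonal tubes, when first the length and then the circumference tends to infinity. We do not treat Hamiltonian cycles of other domains.

The derivation in \cite{BSY} makes three assumptions: a certain solution of the Bethe equations gives an eigenvalue, this eigenvalue is the largest one, and the roots condense. For the six-vertex model the corresponding statements are theorems, by the work of Yang and Yang \cite{YY}, Kozlowski \cite{Koz}, and Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite{DKKMT}. These are the closest precedents of the present paper. Here there are two coupled families of roots, and for $n<2$ the underlying vertex model has complex weights.

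We work with the transfer matrices of Ayyer and Kuniba \cite{AK}. They obtain the Markov matrix of the $t$-PushTASEP from the alternating sum of the transfer matrices $T^k(z)$ of all antisymmetric tensor representations. They expand this sum at $z=0$, where each $T^k$ is an elementary symmetric polynomial, and the signs remove the unwanted transitions. We use the same family and the same normalization at $z=0$. The loop transfer matrix is, up to a change of basis and a constant, $T^1$ at the point where the $R$ matrix becomes the antisymmetrizer. With a shift operator $D$ inserted, the alternating sum of the normalized eigenvalues $\tau_k$ takes the form
\begin{equation}\label{alt0}
\sum_{k=0}^{3}(-1)^k\tau_k(z)D^k=(1-\lambda_0(z)D)(1-\lambda_1(z)D)(1-\lambda_2(z)D),
\end{equation}
and what cancels now are the poles at the Bethe roots. This yields eigenvalues without any Bethe vector, so we never have to show that such a vector is nonzero.

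Let us indicate the other sources of the proof. Factorizations like \eqref{alt0} are standard in the analytic Bethe ansatz \cite{KNS}. The description of the spectrum by fusion relations is due to Maillet and Niccoli \cite{MN} for generic inhomogeneities. We need it for the homogeneous chain and at roots of unity, and we give a separate proof. The deformation from a free fermion point follows the strategy of \cite{YY}, and our argument at that point adapts one of Stroganov \cite{Str}. Positivity of the resolvent kernel is used as in \cite{Koz,DKKMT}. What allows the rank two problem to be closed is that neither uniqueness nor analyticity of the roots is required: \emph{every} ordered real solution condenses, and a topological degree guarantees that one of them gives the largest eigenvalue.

The paper proceeds as follows. Section \ref{sec:model} defines the model and states the theorems. Section \ref{sec:T} introduces $T^k(z)$ and relates it to loops. Section \ref{sec:alt} obtains eigenvalues from the alternating sum. Section \ref{sec:PF}, which contains the main argument, finds the largest eigenvalue. Section \ref{sec:limit} deduces the two main theorems. Appendix \ref{app:irr} proves an irreducibility lemma, and Appendix \ref{app:int} derives \eqref{f0} from \eqref{f}.

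\section{Fully packed loop model}\label{sec:model}

\subsection{Definition and main results}

A \emph{row} of length $L$ is a zigzag path with lower vertices at positions $1,\dots,L$ and upper vertices at positions $\frac32,\dots,L+\frac12$. Each lower vertex has a vertical edge pointing down, and each upper vertex has one pointing up. The vertical edges at $j$ and at $j+\frac12$ both receive the label $j$. Stacking $M$ rows and gluing equally labelled edges gives the $L\times M$ \emph{patch} of the hexagonal lattice, which has $2LM$ vertices. Lattice edges leaving the patch are kept as dangling edges. Joining the two ends of every row, along a \emph{seam}, gives the $L\times M$ \emph{cylinder}.

A \emph{configuration} is a set of edges that contains exactly two of the three edges at each vertex. The other edges are called \emph{dimers}. On the patch a configuration consists of closed loops and of paths between dangling edges. With $0^0=1$, put
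\[
Z_{L,M}(n)=\sum_{\text{configurations}}n^{\#\{\text{closed loops}\}}.
\]

\begin{theorem}\label{th:free}
For $0\le n<2$,
\[
\lim_{L,M\to\infty}\frac{1}{2LM}\log Z_{L,M}(n)=f(n).
\]
\end{theorem}

The \emph{tube} $B_{L,M}$ is obtained from the cylinder by putting a new vertex at the end of each dangling edge, and joining the $L$ new vertices at each rim in a cycle. It is a cubic planar graph with $2L(M+1)$ vertices. All its faces are hexagons, apart from $2L$ pentagons and two $L$-gons. Let $\Ham(L,M)$ be its number of Hamiltonian cycles.

\begin{theorem}\label{th:ham}
Let $L\to\infty$ through odd multiples of $3$. Then
\[
\lim_{L}\,\liminf_{M\to\infty}\Ham(L,M)^{\frac1{2LM}}
=\lim_{L}\,\limsup_{M\to\infty}\Ham(L,M)^{\frac1{2LM}}=\frac{3^{3/4}}{2}.
\]
\end{theorem}

\subsection{The loop transfer matrix $W$}\label{ss:W}

On the cylinder, the number of vertical dimers is the same below and above a row. We take $L=3m$ and fix this number to be $m$. A \emph{state} is a pair $(X,\alpha)$. Here $X\subset\mathbb Z_L$ is the set of the $m$ dimers. The \emph{link pattern} $\alpha$ pairs the other $2m$ sites by disjoint arcs in a half-infinite cylinder lying below them, up to isotopy. Each arc cuts off a disc, so it has a left end and a right end. The pattern is determined by its set of left ends, which can be any $m$ of the $2m$ sites.

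The matrix $W=W(n,\tn)$ adds one row on top of a state in all possible ways. Each loop that gets closed is erased, and contributes $n$ if it is contractible and $\tn$ otherwise. Let $\Lambda_m=\Lambda_m(n,\tn)$ be the spectral radius of $W$. We write $\|\cdot\|$ for the maximal column sum, so that $\|W^M\|^{1/M}\to\Lambda_m$.

\begin{example}\label{ex:W}
For $L=3$ there are two states up to translation: $\mathsf a$, whose arc avoids the dimer, and $\mathsf b$, whose arc passes under it. We have $W\mathsf a=n\mathsf a+2\mathsf b$ and $W\mathsf b=(\tn+2)\mathsf a$. Hence $\Lambda_1$ is the positive root of $\Lambda^2-n\Lambda-2(\tn+2)$.
\end{example}

When $n=\tn=0$, the isotopy classes can be forgotten. Then $W$ induces a matrix $\overline W$ on pairs consisting of $X$ and a noncrossing pairing. Since $\|\overline W^M\|=\|W^M\|$, its spectral radius is $\Lambda_m(0,0)$.

\begin{lemma}\label{le:irr}
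{\rm(a)} If $m\ge2$ and $n,\tn>0$, then $W$ is irreducible.
{\rm(b)} If $m\ge3$ is odd, then $\overline W$ is primitive.
\end{lemma}

The proof is in Appendix \ref{app:irr}. Both main theorems will follow from the next estimate, whose proof occupies Sections \ref{sec:T}--\ref{sec:PF}.

\begin{theorem}\label{th:PF}
For each $n_0<2$ there is a constant $C$ such that, for all large $m$,
\[
\bigl|\log\Lambda_m(n,\tn)-2Lf(n)\bigr|\le C\log L
\qquad(0\le n\le n_0,\ 0\le\tn\le2).
\]
\end{theorem}

\section{Transfer matrix $T^k(z)$}\label{sec:T}

\subsection{Definition}

Let $V=\mathbb C^3$, with basis $\mathsf v_0,\mathsf v_1,\mathsf v_2$ indexed by three colours. Let $V^k\subset V^{\otimes k}$ be the space of antisymmetric tensors, with its usual basis $\mathsf v_A$ indexed by the $k$-subsets of $\{0,1,2\}$. Define $S^k(z)\in\mathrm{End}(V^k\otimes V)$ as follows. The coefficient of $\mathsf v_A\otimes\mathsf v_b$ in $S^k(z)(\mathsf v_I\otimes\mathsf v_j)$ is zero unless $A+\{b\}=I+\{j\}$ as multisets, and is then
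\begin{equation}\label{S}
(-1)^{\#\{a\in A\text{ strictly between }j\text{ and }b\}}\;t^{\#\{a\in A:\,a>j\}}\,
\bigl(1-t^{[j\in A]}z^{[b=j]}\bigr)z^{[j>b]}.
\end{equation}
Here $[\,\cdot\,]$ is $1$ for a true statement and $0$ for a false one.

For $k=1$ we draw a vertex with colour $i$ on the left edge and colour $j$ on the bottom edge. If $i=j$, its weight is $1-tz$. If $i\ne j$, it is either \emph{straight}, with $i$ leaving to the right and weight $(1-z)t^{[i>j]}$, or \emph{turning}, with $i$ leaving upwards and weight $(1-t)z^{[i<j]}$. In particular $S^1(1)=(1-t)\mathcal P$, where $\mathcal P$ is the flip.

We use two facts from \cite[Sec.~3.2 and Thm.~3.1]{AK}. First, $S^1$ satisfies the Yang--Baxter equation. Second, the operator $S^1_{1,*}(z)S^1_{2,*}(z/t)\cdots S^1_{k,*}(z/t^{k-1})$ on $V^{\otimes k}\otimes V_*$ preserves $V^k\otimes V_*$ and acts there as
\begin{equation}\label{fused}
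(1-z/t)\cdots(1-z/t^{k-1})\,S^k(z).
\end{equation}

Fix $y=(y_0,y_1,y_2)\in\mathbb C^3$ and nonzero $t,x_1,\dots,x_L$, and set $\phi(z)=\prod_j(1-z/x_j)$. The \emph{sector} $(m_0,m_1,m_2)$ of $V^{\otimes L}$ is spanned by the words with $m_a$ letters $a$. Put $K_a=\sum_{b<a}m_b$ and $g=\mathrm{diag}(y_at^{-K_a})$. On this sector we define
\[
T^k(z)=\mathrm{Tr}_{V^k}\Bigl(g^{\otimes k}\,S^k_{0,L}(z/x_L)\cdots S^k_{0,1}(z/x_1)\Bigr)\qquad(0\le k\le3),
\]
where the index $0$ refers to $V^k$. Each $T^k(z)$ preserves the sectors and is a polynomial in $z$ of degree at most $L$.

\subsection{Basic properties}

The matrices $T^1(z)$ commute with each other by the Yang--Baxter equation. At $z=0$ the weight \eqref{S} vanishes for $j>b$. As the sector is preserved, only diagonal terms survive. Similarly, the coefficient of $z^L$ in $T^1(z)$ is diagonal. With $e_k$ the elementary symmetric polynomials, we find
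\begin{equation}\label{ends}
T^k(0)=e_k(y),\qquad T^3(z)=e_3(y)\phi(tz),\qquad
\lim_{z\to\infty}\frac{T^1(z)}{\phi(z)}=\sum_a y_at^{m_a}.
\end{equation}

\begin{lemma}\label{le:fusion}
For $k=1,2$,
\begin{equation}\label{fusion}
T^1(z)\,T^k(z/t)\equiv\phi(z/t)\,T^{k+1}(z)\pmod{\phi(z)}.
\end{equation}
\end{lemma}

\begin{proof}
The left side is a trace over $V\otimes V^k$, in which site $j$ contributes $\mathcal L(z/x_j)$, where $\mathcal L(w)=S^1(w)S^k(w/t)$. By \eqref{fused}, $\mathcal L(w)$ preserves the subspace $V^{k+1}$ of $V\otimes V^k$ and acts on it as $(1-w/t)S^{k+1}(w)$. This subspace contributes the right side of \eqref{fusion}. It is therefore enough to show that $\mathcal L(1)$ induces zero on the quotient.

By \eqref{S}, $S^k(1/t)$ annihilates $\mathsf v_I\otimes\mathsf v_j$ if $j\in I$. Otherwise let $B=I\cup\{j\}$, and let $\mathrm{pos}(b)$ be the rank of $b$ in $B$. The image is then
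\[
-(1-t)\,t^{\#\{a\in B:\,a>j\}-1}\sum_{b\in B}(-1)^{\mathrm{pos}(b)-\mathrm{pos}(j)}\,\mathsf v_{B\setminus b}\otimes\mathsf v_b,
\]
which is completely antisymmetric. Since $S^1(1)=(1-t)\mathcal P$, the image of $\mathcal L(1)$ lies in $V^{k+1}\otimes V$.
\end{proof}

\subsection{$W$ from $T^1$}

From now on, except in Section \ref{ss:system}, we take $L=3m$, all $x_j=1$, and
\begin{equation}\label{par}
q=e^{\ii\gamma},\quad t=q^{-2},\quad y=(1,e^{\ii\varphi},e^{-\ii\varphi}),\quad
n=2\cos\gamma,\quad\tn=2\cos\varphi.
\end{equation}
The pair $(\gamma,\varphi)$ ranges over $\mathcal U=(0,\frac\pi2)^2$. The following lemma is a version of the usual correspondence between loops and arrows \cite{BKW,Res,MS}.

\begin{lemma}\label{le:loop}
On the sector $(m,m,m)$, the matrix $T^1(q^2)$ has the same characteristic polynomial as $q^{2m}(q-q^{-1})^LW$.
\end{lemma}

\begin{proof}
At $z=q^2$, vertices with $i=j$ have weight zero. After division by $q-q^{-1}$, a straight vertex has weight $(-q)^{\sgn(j-i)}$ and a turning vertex has weight $q^{\sgn(j-i)}$.

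Let $a$ be the colour on the seam. A row transforms the word $(a,\sigma)$ into $(\sigma',a)$, and the straight vertices are the transpositions of unequal neighbouring letters. With $\inv$ the number of inversions, their total weight is
\[
(-q)^{\inv(\sigma',a)-\inv(a,\sigma)}=(-q)^{\inv\sigma'-\inv\sigma}\,q^{2m}t^{K_a}.
\]
So $T^1(q^2)$ is conjugate to $q^{2m}(q-q^{-1})^L\widetilde T$. In $\widetilde T$, straight vertices have weight $1$, turning vertices have weight $q^{\sgn(j-i)}$, and the seam has weight $y_a$.

Split each vertex into a lower vertex, carrying the left and bottom edges, and an upper vertex, carrying the other two. Join them by a middle edge. Read colour $0$ as a dimer, colour $1$ as a strand directed up or right, and colour $2$ as a strand directed the opposite way. There are two kinds of vertices.
\begin{itemize}
\item If one colour is $0$, a strand passes through the middle edge. The weight is $q$ when the horizontal line changes from a dimer to a strand, $q^{-1}$ for the opposite change, and $1$ otherwise. These factors cancel around the row.
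\item If the colours are $1$ and $2$, the middle edge is a dimer and two strands make a half-turn. The weight is a product of $q^{1/2}$ for each clockwise half-turn and $q^{-1/2}$ for each anticlockwise one.
\end{itemize}
After summing over its two directions, a contractible loop has weight $n$ and a noncontractible loop has weight $\tn$.

Define $\iota(X,\alpha)$ by placing $\mathsf v_0$ on $X$, and placing
\[
q^{1/2}e^{-\ii\epsilon\varphi}\,\mathsf v_1\otimes\mathsf v_2+q^{-1/2}e^{\ii\epsilon\varphi}\,\mathsf v_2\otimes\mathsf v_1
\]
on the left and right ends of each arc. Here $\epsilon=1$ if the arc crosses the seam and $\epsilon=0$ otherwise. The total turning and the signed number of seam crossings of an arc depend only on its isotopy class. Hence $\widetilde T\iota=\iota W$, identically in $q^{1/2}$. As $q\to\infty$, the leading term of $\iota(X,\alpha)$ has colour $1$ exactly on the left ends. So $\iota$ is a square matrix that is invertible for generic $q$, and the characteristic polynomials agree identically.
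\end{proof}

\section{Eigenvalues from the alternating sum}\label{sec:alt}

\subsection{The fusion system}\label{ss:system}

In this subsection $x,y,t$ are arbitrary, except that $\phi(z)$ and $\phi(z/t)$ are coprime. Let $P_1$ be a polynomial of degree at most $L$ with $P_1(0)=e_1(y)$. There are unique polynomials $P_2,P_3$ of degree at most $L$ with
\begin{equation}\label{system}
P_{k+1}(0)=e_{k+1}(y),\qquad
P_1(z)P_k(z/t)\equiv\phi(z/t)P_{k+1}(z)\pmod{\phi(z)}\qquad(k=1,2).
\end{equation}
We call $P_1$ \emph{admissible} if $P_3(z)=e_3(y)\phi(tz)$.

\begin{proposition}\label{pr:spec}
The admissible polynomials are exactly the joint eigenvalues of $T^1(z)$ on $V^{\otimes L}$.
\end{proposition}

\begin{proof}
Suppose $T^1(z)$ acts on a vector by $P_1(z)$. By \eqref{ends} and \eqref{fusion}, $T^2(z)$ and $T^3(z)$ act on it by $P_2(z)$ and $P_3(z)$. Thus $P_1$ is admissible. We prove the converse in three steps.

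{\em Step 1.} Admissibility is a system of $L$ equations of degree at most $3$ in the $L$ free coefficients of $P_1$. Its cubic part is the same system with $y=0$. We claim that the latter has only the zero solution.

Let $y=0$ and $P_1\ne0$. Write $P_1/\phi=zA_1/\delta$ in lowest terms. Then $\delta$ divides $\phi$, and $\deg A_1<\deg\delta$. By \eqref{system}, we have $P_k/\phi=zA_k/\delta$ with $\deg A_k<\deg\delta$ for all $k$. If $A_{k+1}=0$, then \eqref{system} shows that $\delta$ divides $A_k(z/t)$, so $A_k=0$. Hence $P_3\neq0$, as claimed. By B\'ezout's theorem there are at most $3^L$ admissible polynomials.

{\em Step 2.} Take distinct $x_j$ and distinct $y_a$, and let $t\to1$. Then $S^1(z)\to(1-z)\mathrm{Id}$, while $S^1(1)=(1-t)\mathcal P$. Therefore
\[
\frac{T^1(x_j)}{(1-t)\prod_{i\ne j}(1-x_j/x_i)}\longrightarrow\mathrm{diag}(y)\text{ acting at site }j.
\]
So a suitable linear combination of these operators has $3^L$ distinct eigenvalues for $t$ near $1$. Its discriminant is a nonzero rational function of $(x,y,t)$. On the dense set where it does not vanish there are $3^L$ joint eigenvalues, and by Step 1 they exhaust the admissible polynomials.

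{\em Step 3.} For any parameters, an admissible $P_1$ is an isolated zero of a holomorphic map $\mathbb C^L\to\mathbb C^L$. Such a zero persists under small perturbations of the map. So $P_1$ is a limit of joint eigenvalues at generic parameters. A subsequence of the corresponding unit eigenvectors converges to a joint eigenvector with eigenvalue $P_1$.
\end{proof}

\subsection{Cancellation of poles}

We return to \eqref{par}. Put $d_a=(3-a)m$. Let $\Omega\subset\mathbb R^{3m}$ be the set of $v=(v^a_r)$ with $v^a_1<\dots<v^a_{d_a}$ for $a=1,2$. Set also $v^0_r=0$ for $1\le r\le L$, and define
\[
Q_a(z)=\prod_{r=1}^{d_a}\bigl(1-zq^{-a}e^{-2v^a_r}\bigr),\qquad
\lambda_a(z)=y_a\frac{Q_a(tz)}{Q_a(z)}\frac{Q_{a+1}(z/t)}{Q_{a+1}(z)}\qquad(a=0,1,2).
\]
Thus $Q_0=\phi$ and $Q_3=1$, and the zeros of $Q_a$ lie on the ray $\arg z=a\gamma$. Let $D$ act by $Dh(z)=h(z/t)D$, and define $\tau_0,\dots,\tau_3$ by \eqref{alt0}.

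For $0<c\le\pi$, put $\theta_c(x)=2\arctan(\tanh x\cot\frac c2)$. Then
\begin{equation}\label{phase}
\frac{1-e^{-\ii c}e^{2x}}{1-e^{\ii c}e^{2x}}=-e^{-\ii c}e^{\ii\theta_c(x)}.
\end{equation}
With $\varphi_1=-\varphi$ and $\varphi_2=2\varphi$, introduce the counting functions
\[
2\pi\xi_a(x)=\varphi_a+\sum_{b=a\pm1}\sum_{r=1}^{d_b}\theta_\gamma(x-v^b_r)-\sum_{r=1}^{d_a}\theta_{2\gamma}(x-v^a_r)\qquad(a=1,2).
\]
Since $d_{a-1}+d_{a+1}=2d_a$, equation \eqref{phase} gives
\begin{equation}\label{ratio}
\frac{\lambda_{a-1}}{\lambda_a}\bigl(q^ae^{2x}\bigr)=(-1)^{d_a}e^{2\pi\ii\xi_a(x)}.
\end{equation}
By a \emph{solution} we mean a point $v\in\Omega$ that satisfies the Bethe equations
\begin{equation}\label{BE}
\xi_a(v^a_r)=I^a_r:=r-\frac{d_a+1}{2}\qquad(a=1,2;\ 1\le r\le d_a).
\end{equation}

\begin{proposition}\label{pr:bethe}
For every solution, $\phi\tau_1$ is an admissible polynomial.
\end{proposition}

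\begin{proof}
Two neighbouring factors in \eqref{alt0} multiply to
\[
1-(\lambda_{a-1}+\lambda_a)(z)\,D+\lambda_{a-1}(z)\lambda_a(z/t)\,D^2.
\]
The polynomial $Q_a$ drops out of the last coefficient. The middle coefficient has no pole at the zeros of $Q_a$, because the ratio \eqref{ratio} equals $-1$ there.

First group the last two factors, and write their product as $\sum_k(-1)^k\sigma_kD^k$. Here $\sigma_0=1$, $\sigma_1=\lambda_1+\lambda_2$, $\sigma_2=y_1y_2Q_1(tz)/Q_1(z)$ and $\sigma_3=0$. Each $Q_1\sigma_k$ is a polynomial, and
\begin{equation}\label{tau}
\tau_k(z)=\sigma_k(z)+\lambda_0(z)\,\sigma_{k-1}(z/t).
\end{equation}
The numerator of $\lambda_0$ contains $Q_1(z/t)$, so $\phi Q_1\tau_k$ is a polynomial.

Next group the first two factors. This shows that $\tau_1$ and $\tau_2$ have no pole on the ray $\arg z=\gamma$, since the denominators that remain vanish only on the rays $\arg z=0$ and $\arg z=2\gamma$. Also $\tau_3=e_3(y)\phi(tz)/\phi(z)$. Hence $P_k=\phi\tau_k$ is a polynomial of degree at most $L$, with $P_k(0)=e_k(y)$.

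Finally, near $z=1$ the function $\tau_k(z/t)-\sigma_k(z/t)$ is $\phi(z)$ times a regular function, by \eqref{tau}. The functions $\sigma_j(z)$ and $\sigma_j(z/t)$ are regular there. So $\tau_1(z)\tau_k(z/t)$ and $\tau_{k+1}(z)$ both have the singular part of $\lambda_0(z)\sigma_k(z/t)$. This is the congruence in \eqref{system}.
\end{proof}

Guided by Lemma \ref{le:loop}, we attach to a solution the number
\begin{equation}\label{Lam}
\Lambda(v)=\frac{(\phi\tau_1)(q^2)}{q^{2m}(q-q^{-1})^L}=(-q)^m\sigma_1(q^2).
\end{equation}
The second equality holds because $\lambda_0(q^2)=0$.

\begin{lemma}\label{le:good}
The number $\Lambda(v)$ depends continuously on $(v,\gamma,\varphi)$ along the set of solutions. For fixed $(\gamma,\varphi)$ it takes finitely many values. For $(\gamma,\varphi)$ in a dense subset $\mathcal U'\subset\mathcal U$, all these values are eigenvalues of $W$.
\end{lemma}

\begin{proof}
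The polynomial $\phi\tau_1$ is determined by its values at $L+1$ points of the lower half-plane, and these values are continuous. By Propositions \ref{pr:spec} and \ref{pr:bethe}, it is a joint eigenvalue of $T^1(z)$ in some sector $(m_0,m_1,m_2)$. This gives finiteness. Letting $z\to\infty$ and using \eqref{ends}, we get $\sum_ay_at^{m_a}=t^m\sum_ay_a$. Unless the sector is $(m,m,m)$, this is a nontrivial analytic condition on $(\gamma,\varphi)$. Let $\mathcal U'$ be the set where none of these finitely many conditions holds, and apply Lemma \ref{le:loop}.
\end{proof}

\section{$\Lambda_m$ from Bethe roots}\label{sec:PF}

Throughout this section $m\ge2$. We show that some solution gives $\Lambda_m$, and then estimate $\Lambda(v)$ for all solutions.

\subsection{Degree of the Bethe equations}

Define $F:\overline\Omega\to\mathbb R^{3m}$ by $F^a_r(v)=\xi_a(v^a_r)-I^a_r$.

\begin{lemma}\label{le:deg}
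When $(\gamma,\varphi)$ varies in a compact subset of $\mathcal U$, the zeros of $F$ stay in a compact subset of $\Omega$. The Brouwer degree of $F$ on $\Omega$ at $0$ is $1$.
\end{lemma}

\begin{proof}
On a wall $v^a_r=v^a_{r+1}$ we have $F^a_r-F^a_{r+1}=1$, so there are no zeros on $\partial\Omega$. Next, $x\theta_c(x)=(\pi-c)|x|+O(1)$ and $\sum_rI^a_rv^a_r=\frac12\sum_{r<s}|v^a_r-v^a_s|$. Up to a bounded error, $2\pi F(v)\cdot v$ therefore equals
\[
\sum_{a,r}\varphi_av^a_r+(\pi-\gamma)\Bigl(L\sum_r|v^1_r|+\sum_{r,s}|v^1_r-v^2_s|-2\sum_a\sum_{r<s}|v^a_r-v^a_s|\Bigr).
\]
For $x>0$ let $k_a^\pm(x)=\#\{r:\pm v^a_r>x\}$. Write each absolute value as an integral over $x$. The terms containing $m$ cancel, and the last display becomes
\[
\sum_\pm\int_0^\infty\Bigl(2(\pi-\gamma)\,\mathsf q(k_1^\pm,k_2^\pm)\pm\varphi\,(2k_2^\pm-k_1^\pm)\Bigr)dx,
\qquad \mathsf q(k_1,k_2)=k_1^2-k_1k_2+k_2^2.
\]
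For integers we have $|2k_2-k_1|\le2\mathsf q$, and $\mathsf q\ge1$ unless $k_1=k_2=0$. Hence
\[
2\pi F(v)\cdot v\ge2(\pi-\gamma-\varphi)\max_{a,r}|v^a_r|-C_m.
\]
This proves compactness.

Fix $v^*\in\Omega$ and intersect $\Omega$ with a large ball. The linear homotopy from $F(v)$ to $v-v^*$ has no zero on the sphere, where both maps have positive scalar product with $v$. It has no zero on a wall, where both maps have $r$-th component larger than $(r+1)$-st. So the degree is $1$.
\end{proof}

\subsection{The dimer point}

\begin{lemma}\label{le:base}
At $\gamma=\varphi=\frac\pi3$, every solution satisfies
\begin{equation}\label{dimer}
\Lambda(v)=\prod_{r=1}^{2m}2\cos\frac{\pi I^1_r}{L}=\Lambda_m(1,1).
\end{equation}
\end{lemma}

\begin{proof}
Here $t^3=1$, $y_1=q$ and $y_2=q^{-1}$. Put $H(z)=Q_1(z/t)Q_2(z)$, a polynomial of degree $3m$. Then
\[
Q_1(z)Q_2(z)\sigma_1(z)=qH(z/t)+q^{-1}H(tz).
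\]
Subtract $H(z)$ from the right side. The result vanishes at the $m$ zeros of $Q_2$. It is obtained from $H$ by multiplying the coefficient of $z^k$ by $2\cos\frac{(2k+1)\pi}3-1$, which is zero unless $k\equiv1\pmod 3$. So it equals $z$ times a polynomial in $z^3$ of degree at most $m-1$. The zeros of $Q_2$ have distinct nonzero cubes, so the result is identically zero. We conclude that
\[
\sigma_1(z)=\frac{Q_1(z/t)}{Q_1(z)},\qquad
\tau_1(z)=\frac{Q_1(z/t)}{Q_1(z)}\Bigl(1+\frac{\phi(tz)}{\phi(z)}\Bigr).
\]

Since $\tau_1$ is regular at the zeros of $Q_1$, equation \eqref{phase} gives $e^{\ii L\theta_\gamma(v^1_r)}=-1$. The function $L\theta_\gamma$ increases from $-2\pi m$ to $2\pi m$, so this equation has exactly $2m$ real solutions. Hence $\theta_\gamma(v^1_r)=2\pi I^1_r/L$, and the roots come in pairs $\pm x$. Such a pair contributes to $\sigma_1(q^2)=Q_1(q^4)/Q_1(q^2)$ the factor
\[
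\frac{4\cosh^2x}{-q\,(2\cosh2x-1)}=-q^{-1}\cdot4\cos^2\frac{\theta_\gamma(x)}2.
\]
With \eqref{Lam}, this proves the first equality in \eqref{dimer}.

When $n=\tn=1$, link patterns do not affect the weights. So $\Lambda_m(1,1)$ is the spectral radius of the matrix acting on the sets $X$ alone. In a row, each of the $2m$ lower vertices outside $X$ is matched by a dimer to the upper vertex with label $j$ or $j-1$, where $j$ is its own label. This matrix is $\bigwedge^{2m}(1+\mathsf s)$, where $\mathsf s$ is the shift on $\mathbb C^L$ with a sign $-1$ at the seam. Its eigenvalues are the products of $2m$ distinct numbers $1+e^{\ii k}$ with $e^{\ii kL}=-1$. The largest modulus is the product in \eqref{dimer}.
\end{proof}

\subsection{Deformation}

\begin{proposition}\label{pr:PF}
For every $(\gamma,\varphi)\in\mathcal U$, some solution satisfies $\Lambda(v)=\Lambda_m(n,\tn)$.
\end{proposition}

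\begin{proof}
For $p\in\mathcal U$, let $\mathcal C_p$ be the compact set of solutions, and let $\mathcal C_p^*$ be the subset on which $\Lambda(v)=\Lambda_m(p)$. By Lemma \ref{le:good}, $\mathcal C^*_p$ is open and closed in $\mathcal C_p$. Let $\mathsf d(p)$ be the degree of $F$ on a bounded neighbourhood of $\mathcal C_p^*$ whose closure lies in $\Omega$ and contains no other solution. If $\mathcal C^*_p$ is empty, then $\mathsf d(p)=0$.

Fix $p_0$ and such a neighbourhood $O$. For $p$ near $p_0$ there are no solutions on $\partial O$, so the degree on $O$ is still $\mathsf d(p_0)$. By compactness and continuity, $\Lambda(v)$ is close to $\Lambda_m(p_0)$ for the solutions inside $O$, and stays away from it for those outside.

By Lemma \ref{le:irr}(a) and the Perron--Frobenius theorem, $\Lambda_m(p_0)$ is an algebraically simple eigenvalue of $W$. So $\Lambda_m(p)$ is the only eigenvalue of $W(p)$ close to it. If $p\in\mathcal U'$, it follows that $\mathcal C^*_p=\mathcal C_p\cap O$, and hence $\mathsf d(p)=\mathsf d(p_0)$.

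Thus the value of $\mathsf d$ at any point equals its value at all nearby points of the dense set $\mathcal U'$. This makes $\mathsf d$ locally constant, and so constant on $\mathcal U$. By Lemmas \ref{le:deg} and \ref{le:base}, $\mathsf d(\frac\pi3,\frac\pi3)=1$. Therefore $\mathcal C_p^*$ is never empty.
\end{proof}

\subsection{Condensation}

We use the Fourier transform $\hat h(\omega)=\int e^{\ii\omega x}h(x)dx$. The kernel $p_c=\theta_c'/2\pi$ is
\begin{equation}\label{pc}
p_c(x)=\frac1\pi\frac{\sin c}{\cosh2x-\cos c}\ge0,\qquad
\hat p_c(\omega)=\frac{\sinh((\pi-c)\omega/2)}{\sinh(\pi\omega/2)}.
\end{equation}
Define $s$ and $R$ by
\[
\hat s=\frac{\hat p_\gamma}{1+\hat p_{2\gamma}}=\frac1{2\cosh(\gamma\omega/2)},\qquad
\hat R=\frac{\hat p_{2\gamma}}{1+\hat p_{2\gamma}}=\hat s\cdot\frac{\sinh((\pi-2\gamma)\omega/2)}{\sinh((\pi-\gamma)\omega/2)}.
\]
The last factor is the transform of a rescaled kernel \eqref{pc}. Hence $s,R\ge0$, with
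\[
\textstyle\int s=\frac12,\qquad \int R=\frac{\pi-2\gamma}{2(\pi-\gamma)}<\frac12.
\]
The expected densities of the roots are
\[
\varrho_a(x)=\frac1{3\gamma}\frac{\sin(\pi a/3)}{\cosh(2\pi x/3\gamma)-\cos(\pi a/3)},\qquad
\hat\varrho_a(\omega)=\frac{\sinh((3-a)\gamma\omega/2)}{\sinh(3\gamma\omega/2)}\qquad(a=1,2).
\]
Put $N_a(x)=\frac12\sum_r\sgn(x-v^a_r)$, with $\sgn0=0$, and $\overline N_a(x)=L\int_0^x\varrho_a$. Put also $\overline N_0=N_0$ and $\overline N_3=N_3=0$. Then, for $a=1,2$,
\begin{align}
\xi_a&=\tfrac{\varphi_a}{2\pi}+p_\gamma*(N_{a-1}+N_{a+1})-p_{2\gamma}*N_a,\label{xi}\\
\overline N_a&=p_\gamma*(\overline N_{a-1}+\overline N_{a+1})-p_{2\gamma}*\overline N_a
=s*(\overline N_{a-1}+\overline N_{a+1}).\label{Nbar}
\end{align}

\begin{lemma}\label{le:cond}
For every solution, $G_a=N_a-\overline N_a$ satisfies $\|G_a\|_\infty\le2\pi/\gamma$.
\end{lemma}

\begin{proof}
Let $\Phi_a=N_a-\xi_a$. Substitute $N_a=\xi_a+\Phi_a$ in the last term of \eqref{xi}, and apply $1-R\,*$, which is the inverse of $1+p_{2\gamma}\,*$. This gives
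\begin{equation}\label{res}
\xi_a=c_a+s*(N_{a-1}+N_{a+1})-R*\Phi_a,
\end{equation}
with a constant $|c_a|\le\frac12$. The middle term is nondecreasing, whatever the roots of the other level may be.

Let $x<x'$ lie in an interval that contains no $v^a_r$. Then $N_a$ is constant on it. With $\osc=\sup-\inf$, equation \eqref{res} gives
\[
\Phi_a(x')-\Phi_a(x)\le(R*\Phi_a)(x')-(R*\Phi_a)(x)\le\Bigl(\int R\Bigr)\osc\Phi_a.
\]
By \eqref{BE}, the one-sided limits of $\Phi_a$ at a root are $\Phi_a(v^a_r\pm0)=\pm\frac12$. Also $\Phi_a(\pm\infty)=-\varphi_a/2\pi\in[-\frac12,\frac12]$. So on each maximal root-free interval, $\Phi_a$ starts at a value at most $\frac12$ and ends at a value at least $-\frac12$. It follows that
\[
\|\Phi_a\|_\infty\le\tfrac12+\Bigl(\int R\Bigr)\osc\Phi_a\le\tfrac12+\frac{\pi-2\gamma}{\pi-\gamma}\|\Phi_a\|_\infty,
\qquad\text{so}\qquad \|\Phi_a\|_\infty\le\frac{\pi}{2\gamma}.
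\]
By \eqref{res} and \eqref{Nbar},
\[
G_a=s*(G_{a-1}+G_{a+1})+c_a+\Phi_a-R*\Phi_a.
\]
Since $G_0=G_3=0$ and $\int s=\frac12$, we get $\max_a\|G_a\|_\infty\le1+3\pi/2\gamma\le2\pi/\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{th:PF}}

Let $\gamma$ be bounded away from $0$. The constants below depend only on this bound. Take any solution, and abbreviate $v_r=v^2_r$ and $I_r=I^2_r$. Put
\[
h(x)=\tfrac12\log\Bigl(1+\frac{\sin^2\gamma}{\sinh^2x}\Bigr).
\]
We have $\log|\lambda_2(q^2e^{2x})|=\sum_rh(x-v_r)$. By \eqref{ratio} and \eqref{Lam}, for any index $r_0$,
\begin{equation}\label{logL}
\log|\Lambda(v)|=\sum_rh(v_r)+\log\bigl|2\sin\pi(\xi_2(0)-I_{r_0})\bigr|.
\end{equation}
If a root equals $0$, this is understood as the limit $x\to0$.

By \eqref{xi} and \eqref{Nbar},
\[
\xi_2=\tfrac{\varphi}{\pi}+\overline N_2+p_\gamma*G_1-p_{2\gamma}*G_2.
\]
Lemma \ref{le:cond} therefore gives $\xi_2(0)=O(1)$ and $\xi_2'=L\varrho_2+O(1)$. For large $m$ we thus have $cL\le\xi_2'\le CL$ on $[-1,1]$.

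Choose $r_0$ with $|\xi_2(0)-I_{r_0}|\le\frac12$. Then $\overline N_2(v_{r_0})=I_{r_0}+O(1)=O(1)$, so $v_{r_0}=O(1/L)$. Hence $|\xi_2(0)-I_{r_0}|$ is comparable to $L|v_{r_0}|$. Consequently $h(v_{r_0})$ and the last term of \eqref{logL} add up to $O(\log L)$.

For $r\ne r_0$ we have $|\xi_2(v_r)-\xi_2(0)|\ge\frac12$, and so $|v_r|\ge c'/L$. For these roots we may replace $h$ by $h_L=\min(h,h(c'/L))$, whose maximum and total variation are $O(\log L)$. Integrating by parts and using Lemma \ref{le:cond}, we obtain
\[
\log|\Lambda(v)|=\sum_rh_L(v_r)+O(\log L)=L\int h\varrho_2+O(\log L).
\]

It remains to compute the integral. Since $h=\pi\int_0^\gamma p_{2c}\,dc$, formula \eqref{pc} gives
\[
\hat h(\omega)=\frac{2\pi\sinh((\pi-\gamma)\omega/2)\sinh(\gamma\omega/2)}{\omega\sinh(\pi\omega/2)}.
\]
By Parseval's identity, $\int h\varrho_2=\frac1{2\pi}\int\hat h\hat\varrho_2=2f(n)$. Proposition \ref{pr:PF} now proves the theorem for $(\gamma,\varphi)\in\mathcal U$. The constants are uniform and the spectral radius is continuous, so the estimate extends to $n=0$ and to $\tn\in\{0,2\}$. \qed

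\begin{example}
The formulas can be checked against Example \ref{ex:W}, where $m=1$. The product in \eqref{dimer} is $3=\Lambda_1(1,1)$. At $\gamma=\frac\pi2$, the equations \eqref{BE} give $v^1_1=-v^1_2$ and $\tanh|v^2_1|=\sqrt2\sin\frac\varphi2$. Then \eqref{logL} gives $|\Lambda(v)|=\sqrt8\cos\frac\varphi2=\sqrt{2(\tn+2)}=\Lambda_1(0,\tn)$.
\end{example}

\section{Free energy and Hamiltonian cycles}\label{sec:limit}

\subsection{Proof of Theorem \ref{th:free}}

We take $\tn=1$.

{\em Step 1: lower bound.} Consider a configuration on the $3m\times M$ cylinder that extends a given state. Each of its loops is a loop of the patch, or uses a bottom edge or a seam edge. All loop weights are at most $2$, so
\[
\Lambda_m^M\le\|W^M\|\le2^{3m+M}Z_{3m,M}(n).
\]
Cutting a patch into three gives $Z_{3m,M}\le4^MZ_{m,M}^3$ in the same way. By Theorem \ref{th:PF},
\[
\frac1{2mM}\log Z_{m,M}(n)\ge f(n)-O\Bigl(\frac{\log m}m+\frac1M\Bigr)
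\]
for all large $m$ and all $M$.

{\em Step 2: triangles.} Let $n>0$. An equilateral triangle of side $\ell$ in the dual triangular lattice contains $\ell^2$ vertices and has $3\ell$ dangling edges. Let $Z^\triangle_\ell$ be its partition function. Some choice $\beta$ of dimers among the dangling edges carries at least a fraction $8^{-\ell}$ of $Z^\triangle_\ell$.

All dangling edges are attached to the same sublattice, which has $\ell$ more vertices in the triangle than the other one. Hence $\beta$ contains exactly $\ell$ dimers.

Tile the plane by reflecting the triangle in its sides, and reflect $\beta$ along with it. An edge crossing a mirror is fixed by that reflection, so the copies of $\beta$ are consistent. The tiling has horizontal period $3\ell$, and a period of a horizontal mirror consists of one copy of each side. So exactly one third of the edges crossing such a mirror are dimers.

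Now let $3\ell$ divide $L$, and let $\ell$ divide $M$. Fill the $2LM/\ell^2$ triangles of the cylinder independently, and attach any fixed link pattern at the bottom. This produces configurations counted by $W^M$. There are at most $3\ell$ loops per triangle that meet a mirror. Therefore
\[
\|W^M\|\ge\bigl(\min(n,1)^{3\ell}\,8^{-\ell}Z^\triangle_\ell\bigr)^{2LM/\ell^2}.
\]
Let $M\to\infty$ and then $L\to\infty$. By Theorem \ref{th:PF}, $\ell^{-2}\log Z^\triangle_\ell\le f(n)+C_n/\ell$.

{\em Step 3: upper bound.} The $L\times M$ patch splits into at most $2LM/\ell^2$ such triangles and $O(\ell(L+M))$ further vertices. Hence
\[
Z_{L,M}(n)\le\bigl(8^\ell Z^\triangle_\ell\bigr)^{2LM/\ell^2}\,C^{\ell(L+M)}.
\]
Letting $L,M\to\infty$ and then $\ell\to\infty$ gives the upper bound for $n>0$. For $n=0$, use $Z_{L,M}(0)\le Z_{L,M}(n)$ and the continuity of $f$. \qed

\subsection{Proof of Theorem \ref{th:ham}}

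A Hamiltonian cycle of $B_{L,M}$ restricts to a configuration on the patch without closed loops. So $\Ham(L,M)\le4^LZ_{L,M}(0)$, and the upper bound follows from Theorem \ref{th:free} and \eqref{f0}.

For the lower bound let $L=3m$, with $m\ge3$ odd. In each rim cycle, use all edges except those between $3i+1$ and $3i+2$. The bottom rim then produces the state $\mathsf a$ with $X=3\mathbb Z_L$ and pairs $\{3i-1,3i+1\}$. Let $\mathsf b$ be the state with the same $X$ and pairs $\{3i+1,3i+2\}$. The top rim closes $\mathsf b$ into a single cycle.

Thus every sequence of $M$ rows that leads from $\mathsf a$ to $\mathsf b$ without closing a loop gives a different Hamiltonian cycle. In other words, $\Ham(L,M)\ge(\overline W^M)_{\mathsf b,\mathsf a}$. By Lemma \ref{le:irr}(b),
\[
\liminf_{M\to\infty}\Ham(L,M)^{1/M}\ge\Lambda_m(0,0).
\]
Theorem \ref{th:PF} and \eqref{f0} complete the proof. \qed

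\appendix

\section{Proof of Lemma \ref{le:irr}}\label{app:irr}

Number the $2m$ sites outside $X$ cyclically. Call an arc \emph{short} if no such site lies between its left and right ends. Let $E_i$ be the operation that joins the strands ending at $i$ and $i+1$, and then creates a short arc between these two sites. We use two types of rows.
\begin{itemize}
\item[(A)] Every vertical dimer moves from position $j$ to position $j+\frac12$. Then $X$ is unchanged, the pattern rotates by one step, and no loop is closed.
\item[(B)] One dimer $j\in X$ with $j+1\notin X$ moves to position $j+\frac32$, and the others move as in (A). Then $j$ \emph{hops} to $j+1$ in $X$. The operation $E_i$ is applied to the two strands that follow $j$, and the pattern rotates by one step.
\end{itemize}
Rows of type (A) can be inserted anywhere. So any sequence of hops can be combined with any word in the $E_i$ of the same length, followed by any rotation.

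Any set $X$ can be taken to any other by hops. A sequence of hops can be lengthened by exactly $L$, by moving every dimer to the place of the next one.

Any pattern $\alpha$ can be taken to any pattern $\alpha'$ by the $E_i$ and rotations. Indeed, $E_1,E_3,\dots,E_{2m-1}$ turn $\alpha$ into a pattern with only short arcs. If $\alpha'$ has an arc that is not short, a minimal such arc $(i,j)$ encloses the short arc $(i+1,i+2)$. Then $\alpha'=E_{i+1}\alpha''$, where $\alpha''$ has the arcs $(i,i+1)$ and $(i+2,j)$ instead. This step closes no loop, and $\alpha''$ has smaller total arc length. Induction proves the assertion.

For (a), a word can be lengthened by one, by applying $E_i$ to a short arc. So its length can be matched with the number of hops, and $W$ is irreducible.

For (b), we omit from $E_1,E_3,\dots,E_{2m-1}$ those operations whose two sites are already paired. Then no loop is closed. A word can be lengthened by two without closing a loop: if $i$ and $i+1$ are paired, apply $E_{i+1}$ and then $E_i$. Since $L$ is odd, the lengths can again be matched, and $\overline W$ is irreducible. Finally, two rows of type (A) fix the pairing of $2i-1$ with $2i$, while $m$ such rows fix the pairing of $i$ with $1-i$ modulo $2m$. As $m$ is odd, $\overline W$ is aperiodic. \qed

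\section{The value $f(0)$}\label{app:int}

Put $\gamma=\frac\pi2$, $x=\pi k$ and $w=e^{-x}$ in \eqref{f}. Then $2f(0)=\int_0^\infty u(x)\,dx/x$, where
\[
u(x)=\frac{w(1-w)}{(1+w)(1+w+w^2)}=\frac{3w^3}{1-w^3}-\frac{4w^2}{1-w^2}+\frac{w}{1-w}.
\]
For $\operatorname{Re}s>1$, termwise integration gives
\[
\int_0^\infty u(x)x^{s-1}dx=\Gamma(s)\zeta(s)\bigl(3^{1-s}-2^{2-s}+1\bigr).
\]
Since $u(0)=0$, the left side is analytic for $\operatorname{Re}s>-1$. Letting $s\to0$ and using $\zeta(0)=-\frac12$, we obtain $2f(0)=\frac32\log3-2\log2$. This is \eqref{f0}.

\end{document}
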